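\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{other}{Theorem}
\renewcommand{\theother}{\Alph{other}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\hol}{\operatorname{Hol}(\mathbb D)}
\newcommand{\Hm}{\mathcal H_\mu}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathbb E}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A boundedness criterion for Hankel matrices]{A boundedness criterion for Hankel matrices acting between spaces of analytic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sequence $\{\mu_n\}$ of complex numbers determines a Hankel matrix $(\mu_{n+k})_{n,k\ge0}$, and with it an operator and a bilinear form on analytic functions in the unit disc. We characterize the boundedness of the form on $X\times Y$ for any two spaces $X$, $Y$ defined by a lattice condition on a derivative. These include the Hardy, Bergman, Besov, Hardy--Sobolev, Bloch and $Q_s$ spaces, and no relation between $X$ and $Y$ is assumed. The form is bounded if and only if each of its two paraproducts is bounded, and if and only if two embeddings of Carleson type hold. This extends the Nehari--Fefferman theorem for $H^2$ and the theorem of Arcozzi, Rochberg, Sawyer and Wick for the Dirichlet space. In particular, we describe the Hankel matrices which are bounded between Besov spaces of arbitrary smoothness, on $Q_s$, and on the Bloch space, with no positivity assumption on the entries.
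\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

Let $\hol$ be the space of analytic functions in the unit disc $\D$, and let $\OO$ consist of those which extend analytically to a larger disc. We write $dA$ for normalized area measure and $\delta(z)=1-|z|^2$.

Given a complex sequence $\mu=\{\mu_n\}_{n\ge0}$, the Hankel matrix $(\mu_{n+k})_{n,k\ge 0}$ sends a polynomial $f(z)=\sum\widehat f(k)z^k$ to
\[
\Hm(f)(z)=\sum_{n=0}^\infty\Big(\sum_{k}\mu_{n+k}\widehat f(k)\Big)z^n .
\]
We associate with $\mu$ the symbol $b$ and the functional $\Lambda$ given by
\[
b(z)=\sum_{n=0}^\infty\overline{\mu_n}\,z^n,\qquad
\Lambda(h)=\sum_{n=0}^\infty\mu_n\widehat h(n)\quad(h\in\OO).
\]
We always assume that $b\in\hol$, which is necessary for all the boundedness properties considered below. The bilinear form of the matrix is $(f,g)\mapsto\Lambda(fg)$. We call $\Hm$ bounded from $X$ into $Y$ if $\|\Hm(f)\|_Y\le C\|f\|_X$ for all polynomials $f$. The extension to the whole of $X$ is discussed in Remark~\ref{abel}.

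When $\mu_n$ is the $n$-th moment of a positive measure on $[0,1)$, boundedness has been investigated on many spaces, starting with Widom \cite{Wi}; see \cite{CGP,GP,GM1,GM2}. For the M\"obius invariant spaces $Q_s$, among which are $Q_1=BMOA$ and the Bloch space $\mathcal B=Q_s$ ($s>1$), Girela and Merch\'an obtained the following answer.

\begin{other}[\cite{GM2}]\label{thA}
Let $\{\mu_n\}$ be the moment sequence of a finite positive measure $\mu$ on $[0,1)$ and let $s,t>0$. Then $\Hm$ is bounded from $Q_s$ into $Q_t$ if and only if $\mu([r,1))\log\frac e{1-r}=O(1-r)$.
\end{other}

Results of this kind rely on the positivity and monotonicity of the entries. For general entries the two model theorems are the following.

\begin{other}[Nehari \cite{Ne}, Fefferman \cite{FS}]\label{thB}
The form $\Lambda(fg)$ is bounded on $H^2\times H^2$ if and only if $|b'|^2\delta\,dA$ is a Carleson measure for $H^2$.
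\end{other}

\begin{other}[Arcozzi, Rochberg, Sawyer and Wick \cite{ARSW}]\label{thC}
Let $\mathcal D$ be the Dirichlet space. The form $\langle fg,B\rangle_{\mathcal D}$ is bounded on $\mathcal D\times\mathcal D$ if and only if $|B'|^2dA$ is a Carleson measure for $\mathcal D$.
\end{other}

Another proof of Theorem~\ref{thC} is given in \cite{CO}, and the theorem is used in \cite{BGSW} to describe the Hankel matrices bounded on $\mathcal D$. Janson, Peetre and Semmes \cite{JPS} treated $H^1$, $BMOA$ and other spaces. Cascante and F\`abrega \cite{CF} treated a weighted Besov space paired with its dual; see also \cite{AP}. For Hardy, Bergman and tent spaces we refer to \cite{CV,PZ,Tent}.

The main obstacle to a general theorem is visible in the identity
\begin{equation}\label{leibniz}
fg=f(0)g(0)+\Pi(f,g)+\Pi(g,f),\qquad \Pi(f,g)(z)=\int_0^zf(\zeta)g'(\zeta)\,d\zeta .
\end{equation}
A Carleson condition controls each of the paraproducts $\Lambda(\Pi(f,g))$ and $\Lambda(\Pi(g,f))$, but their sum might be bounded only because they cancel. This difficulty is pointed out in \cite{ARSW}, where it is bypassed by means of capacitary extremals. The authors of that paper also ask for a common explanation of Theorems~\ref{thB} and~\ref{thC} and their relatives. We prove that in the disc such a cancellation is impossible for a very large class of pairs of spaces.

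Let $I$ run over the dyadic arcs of the unit circle, and let $|I|$ be the normalized length of $I$. The boxes
\[
R_I=\{re^{it}: e^{it}\in I,\ 1-|I|\le r<1-|I|/2\}
\]
form a partition of $\D$. We call $I$ and $J$ neighbours, and write $I\sim J$, if the closures of $R_I$ and $R_J$ meet. A quasi-Banach space $L$ of sequences $x=(x_I)$, containing the finitely supported ones, is an \emph{admissible lattice} if
\begin{itemize}
\item[(A1)] $x\in L$ and $|y|\le|x|$ imply that $y\in L$ and $\|y\|_L\le\|x\|_L$;
\item[(A2)] the map $(\mathcal Nx)_I=\sum_{J\sim I}|x_J|$ is bounded on $L$.
\end{itemize}
Its associate lattice $L'$ is defined by the norm
\[
\|y\|_{L'}=\sup\Big\{\sum_I|x_Iy_I|\,|I|:\|x\|_L\le1\Big\}.
\]
For a function $\phi$ in $\D$, let $[\phi]$ be the sequence $[\phi]_I=\sup_{R_I}|\phi|$. Set
\[
D_mf=\delta^m\sum_{j=0}^m|f^{(j)}|,\qquad
X_L=\{f\in\hol:\ \|f\|_{X_L}=\|[D_mf]\|_L<\infty\}.
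\]
Here $m$ is a large integer, and the space does not depend on it (Lemma~\ref{major}).

For instance, if $0<p<\infty$ and $s\in\mathbb R$, the quasi-norm $(\sum|x_I|^p|I|^{1-sp})^{1/p}$ gives the Besov space
\[
B^p_s=\Big\{f\in\hol:\int_\D(D_mf)^p\,\delta^{-sp-1}\,dA<\infty\Big\}.
\]
This scale contains the Bergman spaces $A^p_\alpha=B^p_{-(\alpha+1)/p}$, the Dirichlet type spaces $\mathcal D^p_\alpha=B^p_{1-(\alpha+1)/p}$, and the M\"obius invariant spaces $B^p=B^p_{1/p}$. The quasi-norm $\|(\sum|I|^{-2s}|x_I|^2\chi_I)^{1/2}\|_{L^p}$ gives the Hardy--Sobolev spaces, and $H^p$ when $s=0$ (see \cite{AB}). The spaces $Q_s$ and $\mathcal B$ are also of this form (Section~\ref{mobius}). Mixed norms and non-radial weights are allowed. The space $H^\infty$ is not covered.

Our main result is the following. Products of sequences are taken termwise.

\begin{theorem}\label{main}
Let $L$ and $M$ be admissible lattices, $X=X_L$ and $Y=X_M$. For every sufficiently large $m$, depending only on $L$ and $M$, the following conditions are equivalent.
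\begin{itemize}
\item[(i)] $|\Lambda(fg)|\le C\|f\|_X\|g\|_Y$ for all polynomials $f,g$.
\item[(ii)] $|\Lambda(\Pi(f,g))|+|\Lambda(\Pi(g,f))|\le C\|f\|_X\|g\|_Y$ for all polynomials $f,g$.
\item[(iii)] For all $f\in X$ and $g\in Y$,
\[
\int_\D\big(|f|\,D_mg+|g|\,D_mf\big)\,D_mb\,\frac{dA}{\delta}\le C\|f\|_X\|g\|_Y .
\]
\item[(iv)] For all $f\in X$ and $g\in Y$,
\[
\big\|[f][D_mb]\big\|_{M'}\le C\|f\|_X,\qquad \big\|[g][D_mb]\big\|_{L'}\le C\|g\|_Y .
\]
\end{itemize}
The best constants in {\rm(i)}, {\rm(iii)} and {\rm(iv)} are comparable, and they dominate the one in {\rm(ii)}, up to factors independent of $\mu$.
\end{theorem}

Thus the matrix $(\mu_{n+k})$ defines a bounded form exactly when both $\big(\frac n{n+k}\mu_{n+k}\big)$ and $\big(\frac k{n+k}\mu_{n+k}\big)$ do.

There is a dual statement for the weak product $X\odot Y$. This is the Banach space of sums $\sum f_ig_i$, normed by the infimum of $\sum\|f_i\|_X\|g_i\|_Y$. Write $\partial X=\{f':f\in X\}$, with the quotient quasi-norm. The case $X=Y=\mathcal D$ of the next result is in \cite{ARSW}.

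\begin{corollary}\label{weak}
Let $X$ and $Y$ be as in Theorem~\ref{main}, and suppose that the polynomials are dense in both. Then $\Pi$ is bounded from $X\times Y$ into $X\odot Y$. Consequently,
\[
\partial(X\odot Y)=\partial X\odot Y+X\odot\partial Y .
\]
\end{corollary}

For the operator $\Hm$ we obtain the following criterion.

\begin{theorem}\label{operator}
Let $L$ and $M$ be admissible lattices. Suppose that $M=M''$ and that $M$ is invariant under reflection of arcs in the real axis. For every sufficiently large $m$, $\Hm$ is bounded from $X_L$ into $X_M$ if and only if
\begin{align}
\big\|[f][D_mb]\big\|_{M}&\le C\|f\|_{X_L},\qquad f\in X_L,\label{opa}\\
\big\|[g][D_mb]\big\|_{L'}&\le C\|g\|_{X_{M'}},\qquad g\in X_{M'}.\label{opb}
\end{align}
\end{theorem}

Recall that a positive measure $\tau$ on $\D$ is a $q$-Carleson measure for $X$ if $X$ embeds continuously in $L^q(\tau)$. Let $p'$ denote the exponent conjugate to $p$.

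\begin{theorem}\label{besov}
Let $1<p,q<\infty$ and $s,t\in\mathbb R$, and let $m$ be sufficiently large. Then $\Hm$ is bounded from $B^p_s$ into $B^q_t$ if and only if both of the following hold.
\begin{itemize}
\item[(i)] $(D_mb)^q\,\delta^{-tq-1}dA$ is a $q$-Carleson measure for $B^p_s$.
\item[(ii)] $(D_mb)^{p'}\delta^{sp'-1}dA$ is a $p'$-Carleson measure for $B^{q'}_{-t}$.
\end{itemize}
\end{theorem}

The pair of spaces in Theorem~\ref{thC} corresponds to $p=q=2$, $s=1/2$, $t=-1/2$. For geometric descriptions of Carleson measures for Besov spaces, see \cite{ARS,Lu,St,Wu}.

On the spaces of Theorem~\ref{thA} the conditions become explicit. Let $S(I)=\bigcup_{J\subset I}R_J$ be the Carleson box over $I$, and let $\ell_I=\log(e/|I|)$.

\begin{theorem}\label{Qs}
\begin{itemize}
\item[(i)] Let $0<s\le t\le1$. Then $\Hm$ is bounded from $Q_s$ into $Q_t$ if and only if
\[
\sup_I\frac{\ell_I^2}{|I|^t}\int_{S(I)}|b'|^2\delta^t\,dA<\infty .
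\]
\item[(ii)] $\Hm$ is bounded on $\mathcal B$ if and only if
\[
\sup_{\D}\,\delta\,|b'|\log\frac e\delta<\infty
\quad\text{and}\quad
\sup_I\frac1{|I|}\int_{S(I)}|b'|\,dA<\infty .
\]
\end{itemize}
\end{theorem}

Some particular cases of the last two theorems overlap with the works cited above; notably, $s=t=1$ in Theorem~\ref{Qs} goes back to \cite{JPS}. In contrast with Theorem~\ref{thA}, the class of Hankel matrices bounded on $Q_s$ depends on $s$ (Remark~\ref{examples}).

Section~\ref{prelim} contains the tools which reduce Theorem~\ref{main} to spaces defined by a pointwise bound on a derivative. Section~\ref{core} treats those spaces and is the heart of the paper. Theorem~\ref{main} and its general consequences are proved in Section~\ref{general}, and Theorem~\ref{Qs} in Section~\ref{mobius}. We write $E_1\lesssim E_2$ for $E_1\le CE_2$, and $E_1\asymp E_2$ if the reverse estimate holds too. In Sections~\ref{prelim} and~\ref{core} the constants depend only on the lattices, on the exponents, and on the constants in \eqref{weight} below.

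\section{Weights and admissible lattices}\label{prelim}

Put $d\lambda=\delta^{-2}dA$ and
\[
K_w(z)=\frac{\delta(w)}{1-\overline wz},\qquad \ka(w,z)=|K_w(z)|,\qquad \rho(z,w)=\ka(w,z)\ka(z,w).
\]
Then $\rho\le1$ and $\rho/2\le\ka\le2$. From $|1-\overline wz|\le|1-\overline w\xi|+|1-\overline\xi z|$ and $\ka\le 2$ we get
\begin{equation}\label{tri}
\ka(w,\xi)\,\ka(\xi,z)\le4\,\ka(w,z).
\end{equation}
For $0\le r\le1$ we have $1-r|z|^2\le\delta(rz)$, so that
\begin{equation}\label{radial}
\ka(rz,z)\ge1,\qquad \ka(z,rz)\ge\delta(z)/\delta(rz).
\end{equation}
The Forelli--Rudin estimate \cite[Lemma 3.10]{Zhu} reads
\begin{equation}\label{FR}
\int_\D\ka(w,z)^\alpha\ka(z,w)^\gamma\,d\lambda(w)\lesssim1,\qquad \alpha>1,\ \gamma>0 .
\end{equation}

Let $N$ be a positive integer. A \emph{weight of order $N$} is a measurable function $u:\D\to(0,\infty)$ such that
\begin{equation}\label{weight}
u(w)\le C\rho(z,w)^{-N}u(z),\qquad z,w\in\D .
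\end{equation}
Fix points $z_I\in R_I$. We have $\lambda(R_I)\asymp1$, and each of $u(w)$, $\ka(w,z)$, $\ka(z,w)$ changes at most by a bounded factor as $w$ ranges over $R_I$. Hence \eqref{FR} gives
\begin{equation}\label{avg}
\sum_Iu(z_I)\rho(z,z_I)^\alpha\asymp\int_\D u(w)\rho(z,w)^\alpha\,d\lambda(w)\lesssim u(z),\qquad \alpha\ge N+2 .
\end{equation}
Direct differentiation shows that
\begin{equation}\label{der}
\delta(z)^l\,|(K_w^m)^{(j)}(z)|\lesssim\ka(w,z)^m\ka(z,w)^l,\qquad 0\le j\le l .
\end{equation}
In particular, $D_mK_w^m\lesssim\rho(\cdot,w)^m$. We define
\[
\|f\|_u=\sup_\D\frac{D_{N+1}f}{u},\qquad T_ma=\int_\D a(w)K_w^m\,d\lambda(w).
\]
Since $u\gtrsim u(0)\delta^N$, every $h\in\OO$ has $\|h\|_u<\infty$ and is the limit of its Taylor polynomials in this norm. If $a$ is bounded and has compact support in $\D$, then $T_ma\in\OO$.

\begin{lemma}\label{atoms}
Let $u$ be a weight of order $N$.
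\begin{itemize}
\item[(i)] $\|f\|_u\asymp\sup_\D D_mf/u$ for every $m>N$.
\item[(ii)] Let $m\ge N+2$. Then $\|T_ma\|_u\lesssim\sup|a|/u$. Conversely, if $\|f\|_u<\infty$, then $f=T_ma$ with $|a|\lesssim D_mf$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $D_mf\le u$, Cauchy's estimates give $D_{m+1}f\lesssim u$. Suppose that $D_{m+1}f\le u$ and $m>N$. By \eqref{radial},
\begin{equation}\label{urad}
u(rz)\lesssim u(z)\big(\delta(rz)/\delta(z)\big)^N .
\end{equation}
Therefore, for $j\le m$,
\[
|f^{(j)}(z)|\le u(0)+\int_0^1\frac{u(rz)}{\delta(rz)^{m+1}}\,|z|\,dr\lesssim\frac{u(z)}{\delta(z)^m}.
\]

(ii) The first assertion follows from \eqref{der} and \eqref{avg}. For the second, set
\begin{equation}\label{coef}
a=(2m-1)\,\delta^m\,\mathcal Rf,\qquad \mathcal R=\prod_{j=m}^{2m-1}\Big(1+\frac zj\frac d{dz}\Big).
\end{equation}
Then $|a|\lesssim D_mf$. Integration in polar coordinates gives, for $R<1$,
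\begin{equation}\label{trunc}
T_m(a\chi_{\{|w|<R\}})(z)=\sum_k\gamma_k(R)\widehat f(k)z^k,
\end{equation}
where $\gamma_k(R)=(2m-1)\binom{2m+k-1}{k}\int_{|w|<R}|w|^{2k}\delta^{2m-2}dA$. These numbers increase to $1$ as $R\to1$, so $T_ma=f$.
\end{proof}

For a linear functional $\Gamma$ on $\OO$ and a weight $W$, let
\[
\|\Gamma\|_W^*=\sup\{|\Gamma(h)|:h\in\OO,\ \|h\|_W\le1\}.
\]

\begin{lemma}\label{dual}
Let $W$ be a weight of order $N$ and let $m\ge N+2$.
\begin{itemize}
\item[(i)] If the functions $\psi_w\in\OO$, $w\in\D$, satisfy $D_m\psi_w\lesssim\rho(\cdot,w)^m$, then for every $\Gamma$,
\[
\sum_IW(z_I)\sup_{w\in R_I}|\Gamma(\psi_w)|\lesssim\|\Gamma\|_W^* .
\]
\item[(ii)] We have
\[
\|\Lambda\|_W^*\asymp\int_\D W(w)|\Lambda(K_w^m)|\,d\lambda(w)\asymp\int_\D W\,D_mb\,\frac{dA}\delta\asymp\sum_IW(z_I)[D_mb]_I|I| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{avg}, every finite sum $h=\sum c_IW(z_I)\psi_{w_I}$ with $w_I\in R_I$ and $|c_I|=1$ has $\|h\|_W\lesssim1$. This proves (i).

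Taking $\psi_w=K_w^m$ in (i), we bound the first integral in (ii) by $C\|\Lambda\|_W^*$. Next apply (i), with $m+1$ in place of $m$, to
\[
\psi_w(z)=j!\,\delta(w)^{m+1}z^j(1-\overline wz)^{-j-1},\qquad 0\le j\le m .
\]
Since $\Lambda(\psi_w)=\delta(w)^{m+1}\overline{b^{(j)}(w)}$, this bounds the sum in (ii), and the sum dominates the second integral.

Conversely, let $h\in\OO$ and let $a$ be given by \eqref{coef} with $f=h$. Since $\sum|\mu_k\widehat h(k)|<\infty$, \eqref{trunc} yields
\begin{equation}\label{rep}
\Lambda(h)=\lim_{R\to1}\int_{|w|<R}a(w)\Lambda(K_w^m)\,d\lambda(w).
\end{equation}
So the first integral dominates $\|\Lambda\|_W^*$. The same is true with $m+1$ in place of $m$, and
\[
|\Lambda(K_w^{m+1})|=\frac{\delta(w)^{m+1}}{m!}\,|(w^mb)^{(m)}(w)|\lesssim\delta(w)D_mb(w).
\]
Thus the second integral also dominates $\|\Lambda\|_W^*$.
\end{proof}

The next lemma uses a maximal sequence of the kind found in \cite{FJ}. A related axiomatic treatment of function spaces is given in \cite{HN}.

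\begin{lemma}\label{major}
Let $L$ be admissible. There is $N_L$ such that, if $N\ge N_L$ and $0\ne x\in L$, then
\[
u(z)=\sup_I|x_I|\rho(z,z_I)^N
\]
is a weight of order $N$, with constant $16^N$, such that $|x_I|\le u(z_I)$ and $\|[u]\|_L\lesssim\|x\|_L$. The space $X_L$ is the same for all $m>N_L$, with equivalent quasi-norms.
\end{lemma}

\begin{proof}
Two arcs $I,J$ have ancestors of length comparable to $|1-\overline{z_I}z_J|$ which are equal or adjacent. So they can be joined by a chain of at most $C+\log_2(1/\rho(z_I,z_J))$ neighbours. It follows that
\[
u(z_J)\lesssim\sum_{l\ge0}2^{-Nl}(\mathcal N^l|x|)_J .
\]
By (A2), for large $N$ this series converges in $L$ and its sum has quasi-norm $\lesssim\|x\|_L$. Property \eqref{weight} follows from \eqref{tri}. For the last assertion, take $x=[D_mf]$ and apply Lemma~\ref{atoms}(i).
\end{proof}

In particular, for each $f\in X_L$ of quasi-norm $1$ there is a weight $u$ of order $N$ such that
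\begin{equation}\label{adapted}
\|f\|_u\le1\qquad\text{and}\qquad\|F\|_{X_L}\lesssim\|F\|_u\quad\text{for all }F\in\hol .
\end{equation}

\section{Hankel forms acting on weighted Bloch type spaces}\label{core}

In this section $u$ and $v$ are weights of order $N$, and $\nu=N+3$. We prove the following theorem.

\begin{theorem}\label{key}
Suppose that
\begin{equation}\label{hyp}
|\Lambda(FG)|\le\|F\|_u\|G\|_v,\qquad F,G\in\OO .
\end{equation}
Then for every $f$ with $\|f\|_u\le1$ there is a weight $U\ge|f|$ of order $N+4$ such that $\|\Lambda\|^*_{Uv}\lesssim1$. The constant of $U$ in \eqref{weight} depends only on $N$ and on the constant of $u$.
\end{theorem}

We first prove the estimate with a square function in place of $U$. We then split $f$ according to the size of its radial maximal function, and show that the square functions of $u$ and $v$ control all the resulting errors.

Define
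\[
S_u(z)^2=\int_\D u(w)^2\ka(w,z)^{2\nu-2}\,d\lambda(w)\asymp\sum_Iu(z_I)^2\ka(z_I,z)^{2\nu-2},
\]
and define $S_v$ likewise. The integral is finite because $u\lesssim u(0)\delta^{-N}$. By \eqref{tri}, $S_u(w)\ka(w,z)^{\nu-1}\lesssim S_u(z)$. Hence $S_u$ is a weight of order $\nu-1$, and $u(0)+u(z)\lesssim S_u(z)$.

For independent random signs $\eps_I$, let
\begin{equation}\label{random}
F^\eps=\sum_I\eps_Iu(z_I)K_{z_I}^{\nu-1}.
\end{equation}
Since $\nu-1=N+2$, \eqref{avg} and \eqref{der} show that $\|F^\eps\|_u\lesssim1$, and the same holds for all partial sums. The use of Khinchine's inequality for such sums is due to Luecking \cite{Lu}.

\begin{lemma}\label{square}
If \eqref{hyp} holds and $W=S_uv+uS_v$, then $\|\Lambda\|_W^*\lesssim1$.
\end{lemma}

\begin{proof}
Write $p=\nu-1$, $\varphi_w(z)=(w-z)/(1-\overline wz)$, and $\psi_{w,j}=\varphi_w^jK_w^p$ for $0\le j\le p$. As $|\varphi_w^{(i)}(z)|\lesssim|1-\overline wz|^{-i}$, we have $D_p\psi_{w,j}\lesssim\rho(\cdot,w)^p$.

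Let $F$ be a finite partial sum of \eqref{random}. The functional $\Gamma(G)=\Lambda(FG)$ has $\|\Gamma\|_v^*\lesssim1$. By Lemma~\ref{dual}(i),
\[
\int_\D v(w)|\Lambda(F\psi_{w,j})|\,d\lambda(w)\lesssim1 .
\]
Taking expectations, and using Khinchine's inequality and monotone convergence, we obtain
\begin{equation}\label{kh}
\int_\D v(w)\Big(\sum_Iu(z_I)^2\big|\Lambda(K_{z_I}^p\psi_{w,j})\big|^2\Big)^{1/2}d\lambda(w)\lesssim1 .
\end{equation}

For $\xi,w\in\D$, the quotient $K_w/K_\xi$ is a linear combination of $1$ and $\varphi_w$. By \eqref{tri}, its modulus is at most $4/\ka(\xi,w)$ in $\D$. So $(\ka(\xi,w)K_w/K_\xi)^p=P\circ\varphi_w$, where $P$ is a polynomial of degree at most $p$ bounded by $4^p$ in $\D$. The coefficients $\alpha_j$ of $P$ are then bounded by $4^p$, and
\[
\ka(\xi,w)^pK_w^{2p}=\sum_{j=0}^p\alpha_j\,K_\xi^p\,\psi_{w,j}.
\]
Apply $\Lambda$, take $\xi=z_I$, multiply by $u(z_I)$, and take the $\ell^2$ norm in $I$. Together with \eqref{kh} this gives
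\[
\int_\D S_u(w)v(w)|\Lambda(K_w^{2p})|\,d\lambda(w)\lesssim1 .
\]
The same holds with $u$ and $v$ interchanged. Since $W$ has order $2p-2$, Lemma~\ref{dual}(ii) finishes the proof.
\end{proof}

The next two lemmas do not involve $\Lambda$. They concern the function $\sigma$ defined by
\[
\sigma(z)^2=\int_\D u(w)^2\ka(w,z)^{2\nu}\ka(z,w)^{1/2}\,d\lambda(w),
\]
which will control derivatives of low order. Clearly $u\lesssim\sigma\lesssim S_u$, and \eqref{tri} gives
\begin{equation}\label{sig}
\sigma(w)\lesssim\sigma(z)\,\ka(w,z)^{-\nu}\ka(z,w)^{-1/4}.
\end{equation}

\begin{lemma}\label{energy}
For $z\in\D$ and every nonempty measurable set $E\subset\D$,
\begin{gather}
\int_0^1\sigma(rz)^2\,\frac{|z|\,dr}{\delta(rz)}\lesssim S_u(z)^2,\label{en1}\\
\int_E\sigma(w)^2\ka(w,z)^{2\nu}\,d\lambda(w)\lesssim\sup_ES_u^2 .\label{en2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{tri},
\[
\sigma(\xi)^2\ka(\xi,z)^{2\nu-2}\lesssim\int_\D u(w)^2\ka(w,z)^{2\nu-2}\rho(w,\xi)^{1/2}\,d\lambda(w)\lesssim A_z(|\xi|),
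\]
where
\[
A_z(r)=\int_\D u(w)^2\ka(w,z)^{2\nu-2}\min\Big\{\frac{\delta(w)}{\delta(r)},\frac{\delta(r)}{\delta(w)}\Big\}^{1/2}d\lambda(w).
\]
Fubini's theorem shows that $\int_0^1A_z(r)\,dr/\delta(r)\lesssim S_u(z)^2$. Since $\ka(rz,z)\ge1$, \eqref{en1} follows. Since $\int_0^{2\pi}\ka(re^{it},z)^2dt\le2\pi\delta(r)$, we also get
\begin{equation}\label{en3}
\int_\D\sigma(\xi)^2\ka(\xi,z)^{2\nu}\,d\lambda(\xi)\lesssim S_u(z)^2 .
\end{equation}

For \eqref{en2} we argue as in the classical weak maximum principle for potentials. Choose $z'\in E$ with $|1-\overline{z'}z|\le2\inf_{w\in E}|1-\overline wz|$. For $w\in E$ we have $|1-\overline wz'|\le3|1-\overline wz|$, that is, $\ka(w,z)\le3\ka(w,z')$. Now apply \eqref{en3} at $z'$.
\end{proof}

\begin{lemma}\label{osc}
If $\|F\|_u\le1$, then $\delta^j|F^{(j)}|\lesssim\sigma$ for each $j\ge1$, and
\begin{equation}\label{oscF}
|F(rw)-F(rz)|\lesssim\sigma(z)\,\ka(w,z)^{-\nu-1}\ka(z,w)^{-1/2}
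\end{equation}
for $z,w\in\D$ and $0\le r\le1$.
\end{lemma}

\begin{proof}
Write $F=T_{\nu+2}\,a$ with $|a|\lesssim u\lesssim\sigma$. By \eqref{der}, \eqref{sig} and \eqref{FR},
\[
\delta(z)^j|F^{(j)}(z)|\lesssim\sigma(z)\int_\D\ka(w,z)^2\ka(z,w)^{3/4}\,d\lambda(w)\lesssim\sigma(z).
\]
By \eqref{sig} and \eqref{radial} we then have
\[
|F'(r\xi)|\lesssim\sigma(r\xi)/\delta(r\xi)\lesssim\sigma(\xi)/\delta(\xi).
\]
We integrate this along the segment $\xi=(1-t)z+tw$, $0\le t\le 1$. On it,
\[
\delta(\xi)\ge(1-t)\delta(z)+t\delta(w),\qquad|1-\overline\xi z|\le(1-t)\delta(z)+t|1-\overline wz| .
\]
Hence $\ka(\xi,z)\ge\ka(w,z)/2$ and $\ka(z,\xi)\ge\ka(z,w)/2$, so that
\[
\sigma(\xi)\lesssim\sigma(z)\ka(w,z)^{-\nu}\ka(z,w)^{-1/4}.
\]
Moreover,
\[
\int\frac{|d\xi|}{\delta(\xi)}\le\int_0^1\frac{|1-\overline wz|\,dt}{((1-t)\delta(z))^{1/4}(t\delta(w))^{3/4}}\lesssim\ka(z,w)^{-1/4}\ka(w,z)^{-3/4}.
\]
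These two estimates give \eqref{oscF}.
\end{proof}

In the proof below we test the form on pairs in which the first function is nearly constant on the set carrying the second. This idea comes from \cite{MV,ARSW}, where such functions are obtained from equilibrium potentials. Here they are built from $f$ itself, by means of the Az\'ema--Yor identity for a running maximum \cite{AY}.

\begin{proof}[Proof of Theorem~\ref{key}]
In this proof $m=5\nu$ and $\beta(w)=\Lambda(K_w^m)$. Write $f=T_ma$ with $|a|\lesssim u$, and set
\[
\phi=\operatorname{Re}(f-f(0)),\qquad\Phi(z)=\max_{0\le r\le1}\phi(rz)\ge0 .
\]
By \eqref{oscF},
\begin{equation}\label{Phi1}
|\Phi(w)-\Phi(z)|\lesssim\sigma(z)\,\ka(w,z)^{-\nu-1}\ka(z,w)^{-1/2}.
\end{equation}
Thus $\Phi+S_u$ is a weight of order $\nu+1=N+4$. It is enough to prove that
\begin{equation}\label{goal}
\int_\D\Phi\,v\,|\beta|\,d\lambda\lesssim1 .
\end{equation}
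Indeed, $|f|$ is at most the sum $U$ of $CS_u$ and the four functions $\Phi$ associated with $\pm f$ and $\pm if$. Then \eqref{goal} and Lemmas~\ref{square} and~\ref{dual}(ii) give $\|\Lambda\|_{Uv}^*\lesssim1$.

\smallskip
\emph{Step 1. The pieces of $f$.} Fix a nonnegative $C^1$ function $\theta$, supported in $(1,2)$, with integral $1$. For $j\in\mathbb Z$ put
\[
\theta_j(t)=\theta(2^{-j}t),\qquad a_j=\theta_j(\Phi)\,a,\qquad F_j=T_ma_j .
\]
The function $a_j$ vanishes outside $P_j=\{2^j<\Phi<2^{j+1}\}$, and the sets $P_j$ are disjoint. By \eqref{der}, \eqref{Phi1}, \eqref{sig} and \eqref{FR},
\begin{align*}
&\delta(z)\big|F_j'(z)-\theta_j(\Phi(z))f'(z)\big|\\
&\qquad\lesssim2^{-j}\int_\D|\Phi(w)-\Phi(z)|\,u(w)\,\ka(w,z)^m\ka(z,w)\,d\lambda(w)\\
&\qquad\lesssim2^{-j}\sigma(z)^2\int_\D\ka(w,z)^{m-2\nu-1}\ka(z,w)^{1/4}\,d\lambda(w)\lesssim2^{-j}\sigma(z)^2 .
\end{align*}
Also $|F_j(0)|\lesssim u(0)\lesssim S_u(z)$. Fix $z$, and write $x(r)=\phi(rz)$ and $y(r)=\Phi(rz)$. Integrating along the radius and using \eqref{en1}, we find that
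\begin{equation}\label{ito}
\Big|\operatorname{Re}F_j(z)-\int_0^1\theta_j(y(r))\,x'(r)\,dr\Big|\lesssim S_u(z)+2^{-j}S_u(z)^2 .
\end{equation}

The function $y$ is the running maximum of $x$. It is Lipschitz, and it is locally constant where $y>x$. Hence $(y-x)y'=0$ almost everywhere. With $\Theta_j(t)=\int_0^t\theta_j$, this gives
\[
\theta_j(y)\,x'=\big(\Theta_j(y)-\theta_j(y)(y-x)\big)'\quad\text{a.e.}
\]
Since $x(0)=y(0)=0$, the integral in \eqref{ito} equals $2^j$ whenever $\Phi(z)\ge2^{j+1}$.

Consequently there is a constant $\eta>0$ such that $|F_j|\ge2^{j-1}$ on
\[
E_j=\{z\in\D:\ 2^{j+2}\le\Phi(z)<2^{j+3},\ S_u(z)\le\eta2^j\}.
\]
The sets $E_j$ are disjoint, and $\Phi\le8S_u/\eta$ outside their union. Therefore
\[
\Phi\lesssim S_u+\sum_j|F_j|\chi_{E_j}.
\]
In view of Lemmas~\ref{square} and~\ref{dual}(ii), \eqref{goal} reduces to
\begin{equation}\label{goal2}
\sum_j\int_{E_j}|F_j|\,v\,|\beta|\,d\lambda\lesssim1 .
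\end{equation}

\smallskip
\emph{Step 2. Separation of $P_j$ from $E_j$.} We claim that
\begin{equation}\label{sep}
\int_{E_j}v(w)\,\ka(w,\xi)^{3\nu+2}\,d\lambda(w)\lesssim S_v(\xi),\qquad\xi\in P_j .
\end{equation}
Let $w\in E_j$. Put $\xi'=\xi$ if $|\xi|\le|w|$, and $\xi'=|w|\xi/|\xi|$ otherwise. Then $\Phi(\xi')\le\Phi(\xi)$, $\delta(\xi')\ge\delta(w)$, and $|1-\overline w\xi'|\le2|1-\overline w\xi|$. Thus
\[
\ka(\xi',w)\ge\ka(w,\xi')\ge\ka(w,\xi)/2 .
\]
Applying \eqref{Phi1} with $(w,\xi')$ in place of $(z,w)$, we get
\[
2^j\le\Phi(w)-\Phi(\xi')\lesssim\sigma(w)\,\ka(w,\xi)^{-\nu-2}.
\]
So the left side of \eqref{sep} is at most a constant times
\[
2^{-j}\int_{E_j}v(w)\sigma(w)\ka(w,\xi)^{2\nu}d\lambda(w)\lesssim2^{-j}S_v(\xi)\Big(\int_{E_j}\sigma(w)^2\ka(w,\xi)^{2\nu}d\lambda(w)\Big)^{1/2}.
\]
By \eqref{en2} and the definition of $E_j$, the last factor is $\lesssim2^j$. This proves \eqref{sep}.

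\smallskip
\emph{Step 3. Testing the form.} Fix $R<1$, and put
\[
\widetilde F_j=T_m(a_j\chi_{\{|w|<R\}}),\qquad\widetilde E_j=E_j\cap\{|w|<R\}.
\]
As $R\to1$, $\widetilde F_j\to F_j$ pointwise. By Fatou's lemma it suffices to prove \eqref{goal2} for $\widetilde F_j$ and $\widetilde E_j$, uniformly in $R$. Since $\Phi$ is bounded for $|w|<R$ and $S_u\gtrsim u(0)$, only finitely many of the $\widetilde E_j$ are nonempty. From now on we sum over those indices only.

Choose measurable functions $c_j$ with $|c_j|=v\chi_{\widetilde E_j}$ and $c_j\widetilde F_j\beta\ge0$, and let $G_j=T_mc_j$. The functions $\widetilde F_j$ and $G_j$ belong to $\OO$. The $P_j$ are disjoint and so are the $E_j$. Hence Lemma~\ref{atoms} gives
\[
\Big\|\sum_j\eps_j\widetilde F_j\Big\|_u\lesssim1,\qquad\Big\|\sum_j\eps_jG_j\Big\|_v\lesssim1
\]
for every choice of signs. Applying \eqref{hyp} to these two sums and averaging over the signs, we obtain
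\begin{equation}\label{diag}
\Big|\sum_j\Lambda(\widetilde F_jG_j)\Big|\lesssim1 .
\end{equation}
Define $h\in\OO$ by
\[
h(z)=\sum_j\int_\D c_j(w)\big(\widetilde F_j(z)-\widetilde F_j(w)\big)K_w(z)^m\,d\lambda(w).
\]
Then
\[
\sum_j\int_{\widetilde E_j}|\widetilde F_j|\,v\,|\beta|\,d\lambda=\sum_j\Lambda(\widetilde F_jG_j)-\Lambda(h).
\]
By \eqref{diag} and Lemmas~\ref{square} and~\ref{atoms}(i), it only remains to show that
\begin{equation}\label{err}
D_{2m}h\lesssim S_uv+uS_v .
\end{equation}

\smallskip
\emph{Step 4. Proof of \eqref{err}.} By Leibniz's rule, $D_{2m}h(z)$ is bounded by a linear combination of the terms
\[
e_{i,l}(z)=\sum_j\int_{\widetilde E_j}v(w)\,\delta(z)^{2m}\big|\partial_z^i\big(\widetilde F_j(z)-\widetilde F_j(w)\big)\big|\,\big|(K_w^m)^{(l)}(z)\big|\,d\lambda(w),
\]
where $i+l\le2m$.

Suppose that $i\le m$. Lemma~\ref{osc} and \eqref{der} give
\begin{gather*}
\delta(z)^i\big|\partial_z^i\big(\widetilde F_j(z)-\widetilde F_j(w)\big)\big|\lesssim\sigma(z)\rho(z,w)^{-\nu-1},\\
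\delta(z)^{2m-i}\big|(K_w^m)^{(l)}(z)\big|\lesssim\rho(z,w)^m .
\end{gather*}
Since the $E_j$ are disjoint, \eqref{avg} shows that $e_{i,l}\lesssim\sigma v\lesssim S_uv$.

Suppose now that $i>m$. By \eqref{der},
\[
\delta(z)^i|\widetilde F_j^{(i)}(z)|\lesssim\int_{P_j}u(\xi)\rho(z,\xi)^m\,d\lambda(\xi).
\]
By \eqref{der} and \eqref{tri}, for every $\xi\in\D$,
\[
\delta(z)^{2m-i}\big|(K_w^m)^{(l)}(z)\big|\lesssim\ka(w,z)^{3\nu+2}\lesssim\ka(w,\xi)^{3\nu+2}\rho(z,\xi)^{-3\nu-2}.
\]
We integrate first in $w$ and use \eqref{sep}. This yields
\[
e_{i,l}(z)\lesssim\sum_j\int_{P_j}u(\xi)S_v(\xi)\rho(z,\xi)^{2\nu-2}\,d\lambda(\xi)\lesssim u(z)S_v(z).
\]
The last inequality follows from \eqref{avg}, because the $P_j$ are disjoint and $uS_v$ is a weight of order $2\nu-4$. This proves \eqref{err} and the theorem.
\end{proof}

\section{Hankel matrices acting on the spaces $X_L$}\label{general}

\begin{proof}[Proof of Theorem~\ref{main}]
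Let $N=\max\{N_L,N_M\}$ and $m\ge2N+6$. In each implication we normalize the constant in the hypothesis to be $1$.

(i)\,$\Rightarrow$\,(iv): Take $f\in X$ and $y\in M$, both of quasi-norm $1$. Let $u$ be as in \eqref{adapted}, and let $v$ be the weight associated with $y$ in Lemma~\ref{major}. Then $\|F\|_X\lesssim\|F\|_u$ and $\|G\|_Y\lesssim\|G\|_v$. So \eqref{hyp} holds up to a constant, first for polynomials and then, by approximation, in $\OO$. Let $U$ be given by Theorem~\ref{key}. The weight $Uv$ has order $2N+4\le m-2$, and Lemma~\ref{dual}(ii) gives
\[
\sum_I[f]_I\,|y_I|\,[D_mb]_I\,|I|\lesssim\sum_IU(z_I)v(z_I)[D_mb]_I|I|\lesssim1 .
\]
Taking the supremum over $y$, we get the first inequality in (iv). The second follows by symmetry.

(iv)\,$\Rightarrow$\,(iii): Split the integral over the boxes $R_I$, and use that $\int_{R_I}dA/\delta\asymp|I|$.

(iii)\,$\Rightarrow$\,(i) and (ii): Let $f\in X$ and $g\in Y$ be polynomials of quasi-norm $1$, and let $u$ and $v$ be the corresponding weights from \eqref{adapted}. By \eqref{oscF},
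\[
W=(|f|+S_u)\,v+(|g|+S_v)\,u
\]
is a weight of order $2N+4$. If $i+l\le m$ and $i\le m/2$, then Lemmas~\ref{osc} and~\ref{atoms}(i) give
\[
\delta^m|f^{(i)}g^{(l)}|\le\delta^i|f^{(i)}|\,D_{m-i}g\lesssim(|f|+S_u)v\le W .
\]
The case $l\le m/2$ is symmetric.

Let $h$ be one of $fg$, $\Pi(f,g)$, $\Pi(g,f)$. We have shown that $\delta^m|h^{(j)}|\lesssim W$ for $1\le j\le m$. Also $|h(0)|\lesssim W(0)$, so radial integration and \eqref{urad}, applied to $W$, give the same bound for $j=0$. Thus $\|h\|_W\lesssim1$, and by Lemma~\ref{dual}(ii),
\begin{equation}\label{suff}
|\Lambda(h)|\lesssim\int_\D W\,D_mb\,\frac{dA}\delta .
\end{equation}

Let $F^\eps$ be the function \eqref{random}, and let $G^{\eps'}$ be formed in the same way from $v$ and an independent family of signs. Then $\|F^\eps\|_X\lesssim1$ and $\|G^{\eps'}\|_Y\lesssim1$. Khinchine's inequality gives $\E|F^\eps|\asymp S_u$. Since $F\mapsto D_mF(z)$ is a seminorm, we also have, for $z\in R_I$,
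\[
\E\,D_mF^\eps(z)\ge u(z_I)\,D_m(K_{z_I}^{N+2})(z)\gtrsim u(z).
\]
The same estimates hold for $G^{\eps'}$ and $v$. Hence
\[
W\lesssim\E\Big((|f|+|F^\eps|)\,D_mG^{\eps'}+(|g|+|G^{\eps'}|)\,D_mF^\eps\Big),
\]
and (iii) shows that the right side of \eqref{suff} is $\lesssim1$.

Finally, (ii)\,$\Rightarrow$\,(i) follows from \eqref{leibniz}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{weak}]
Let $\Gamma$ be a functional of norm $1$ on $X\odot Y$, and let $\mu_n=\Gamma(z^n)$. Then $|\mu_n|\le\|z^n\|_X\|1\|_Y=O(n^m)$, and condition (i) of Theorem~\ref{main} holds with $C=1$. By condition (ii) and the Hahn--Banach theorem,
\[
\|\Pi(f,g)\|_{X\odot Y}\lesssim\|f\|_X\|g\|_Y
\]
for polynomials. The estimate extends to $X\times Y$ by density, since convergence in any of these spaces implies locally uniform convergence. Thus $X\odot\partial Y\subset\partial(X\odot Y)$, and by symmetry $\partial X\odot Y\subset\partial(X\odot Y)$. The reverse inclusion is the product rule.
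\end{proof}

\begin{proof}[Proof of Theorem~\ref{operator}]
The relation $\sim$ is symmetric and neighbours have comparable lengths, so $M'$ is admissible. For $h\in\hol$, let $\Gamma_h(g)=\sum\widehat h(n)\widehat g(n)$. The symbol of this functional is $\overline{h(\overline z)}$.

Let $v$ range over the weights of a fixed large order $N$, with constant $16^N$, such that $\|[v]\|_{M'}\le1$. By Lemma~\ref{major}, $\sup_v\|\Gamma_h\|_v^*$ is comparable to the norm of $\Gamma_h$ on the polynomials of $X_{M'}$. By Lemmas~\ref{dual}(ii) and~\ref{major} and the reflection invariance, it is also comparable to $\|[D_mh]\|_{M''}$. Therefore
\begin{equation}\label{norming}
\|h\|_{X_M}\asymp\sup\{|\Gamma_h(g)|:\ g\text{ a polynomial},\ \|g\|_{X_{M'}}\le1\}.
\end{equation}
For $h=\Hm(f)$ we have $\Gamma_h(g)=\Lambda(fg)$. The result now follows from Theorem~\ref{main}, applied to $L$ and $M'$.
\end{proof}

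\begin{remark}\label{abel}
Under conditions \eqref{opa} and \eqref{opb}, $\Hm$ is defined and bounded on all of $X_L$, even if the polynomials are not dense, provided that the series $\sum_k\mu_{n+k}\widehat f(k)$ are summed by Abel's method.

Indeed, let $f$ and $u$ be as in \eqref{adapted}, with $[u]\in L$, and put $f_r(z)=f(rz)$. By \eqref{urad}, $\|f_r\|_u\lesssim1$. Condition \eqref{opb} with $g=1$ gives $\|\Lambda\|_u^*<\infty$. By Lemma~\ref{dual}(ii) we may then use dominated convergence in \eqref{rep}, which shows that $\lim_{r\to1}\Lambda(z^nf_r)$ exists for every $n$. These limits grow at most polynomially in $n$, and the norm estimate passes to the limit by \eqref{norming}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{besov}]
The associate of the lattice defining $B^p_s$ is the lattice defining $B^{p'}_{-s}$. If $\Hm$ is bounded, then \eqref{opa} gives
\[
\int_\D|f|^q(D_mb)^q\delta^{-tq-1}dA\lesssim\sum_I[f]_I^q[D_mb]_I^q|I|^{1-tq}\le C\|f\|_{B^p_s}^q .
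\]
This is (i), and \eqref{opb} gives (ii) in the same way. Conversely, (i), (ii) and H\"older's inequality imply condition (iii) of Theorem~\ref{main} for $X=B^p_s$ and $Y=B^{q'}_{-t}$. Then $\Hm$ is bounded by \eqref{norming}.
\end{proof}

\section{Hankel matrices acting on $Q_s$ and on the Bloch space}\label{mobius}

Recall that $f\in\mathcal B$ if $\delta|f'|$ is bounded. By \cite{ASX}, $f\in Q_t$ if and only if $\int_{S(I)}|f'|^2\delta^tdA=O(|I|^t)$. For $0<t\le1$ and $\gamma\in\{0,1\}$, consider the admissible lattices with norms
\begin{gather*}
\|x\|_{t,\gamma}=\sup_J\ell_J^\gamma\Big(\frac1{|J|^t}\sum_{I\subset J}|x_I|^2|I|^t\Big)^{1/2},\\
\|x\|_{\infty,\gamma}=\sup_I\ell_I^\gamma|x_I|,\qquad
\|x\|_{\mathcal C}=\sup_J\frac1{|J|}\sum_{I\subset J}|x_I||I| .
\end{gather*}
They are invariant under reflection. They have the Fatou property, so each coincides with its second associate.

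In these lattices the first derivative suffices. To see this, let $I^{(l)}$ be the $l$-th ancestor of $I$, and put $(\pi_lx)_I=x_{I^{(l)}}$, or $0$ if there is no such ancestor. Treating separately the arcs $I\subset J$ with $I^{(l)}\subset J$ and the remaining $l$ generations, we see that $\pi_l$ has norm $O((1+l)^22^{l/2})$ on each lattice. Hence $\mathcal P=\sum_{l\ge0}2^{-l}\pi_l$ is bounded. Radial integration and Cauchy's estimates give, for $j\ge1$,
\begin{gather*}
[D_jf]\lesssim\mathcal P[D_{j+1}f],\qquad[D_{j+1}f]\lesssim\mathcal N[D_jf],\\
[\delta f']_I\le[D_1f]_I\lesssim|f(0)||I|+(\mathcal P[\delta f'])_I .
\end{gather*}
So $[D_mf]$ belongs to one of these lattices exactly when $[\delta f']$ does. By subharmonicity, the latter condition is equivalent to the corresponding integral or pointwise condition on $f'$. In particular, $\|\cdot\|_{t,0}$ defines $Q_t$ and $\|\cdot\|_{\infty,0}$ defines $\mathcal B$.

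\begin{proof}[Proof of Theorem~\ref{Qs}]
Put $y=[D_mb]$. By the preceding discussion, the condition in (i) means that $\|y\|_{t,1}<\infty$, and those in (ii) mean that $\|y\|_{\infty,1}+\|y\|_{\mathcal C}<\infty$. We apply Theorem~\ref{operator}, with $L$ and $M$ the lattices of the domain and of the target. In this proof constants may depend on $b$.

Suppose that $\Hm$ is bounded. The functions $f_J(z)=\log\frac e{1-\overline{z_J}z}$ form a bounded set in every $Q_s$, and $|f_J|\gtrsim\ell_J$ on $S(J)$. Testing \eqref{opa} on them gives $\|y\|_{t,1}<\infty$ in case (i), and $\|y\|_{\infty,1}<\infty$ in case (ii).

In case (ii), both $L'$ and $M'$ have the norm $\sum|x_I||I|$. The function $g=K_{z_J}^2$ satisfies $|g|\gtrsim1$ on $S(J)$. By \eqref{der} and \eqref{FR},
\[
\|g\|_{X_{M'}}\lesssim\delta(z_J)\int_\D\ka(z,z_J)^{m+1}\ka(z_J,z)\,d\lambda(z)\lesssim|J| .
\]
So \eqref{opb} gives $\|y\|_{\mathcal C}<\infty$.

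For the converse, note that Taylor's formula along a radius gives
\begin{equation}\label{hardy}
[f]_I\lesssim\sum_{J\supset I}[D_mf]_J,\qquad f\in\hol .
\end{equation}
Put $(\mathcal Ax)_J=|J|^{-1}\sum_{I\subset J}|x_I|y_I|I|$. By \eqref{hardy},
\[
\sum_I[g]_I|x_I|y_I|I|\lesssim\sum_J[D_mg]_J(\mathcal Ax)_J|J|\le\|g\|_{X_{M'}}\|\mathcal Ax\|_M .
\]
Thus \eqref{opb} holds as soon as $\mathcal A$ is bounded from $L$ into $M$.

In case (ii) we have $\|\mathcal Ax\|_{\infty,0}\le\|y\|_{\mathcal C}\|x\|_{\infty,0}$. Also, \eqref{hardy} gives $[f]_I\lesssim\ell_I\|f\|_{\mathcal B}$, so \eqref{opa} follows from $\|y\|_{\infty,1}<\infty$.

In case (i), let $x\ge0$ and $\|x\|_{s,0}\le1$. Then $\|x\|_{t,0}\le1$, and $x_I\le1$ for all $I$. Since $|I|/|J|\le(|I|/|J|)^t$ for $I\subset J$, the Cauchy--Schwarz inequality gives
\[
(\mathcal Ax)_J^2\lesssim\ell_J^{-2}|J|^{-t}\sum_{I\subset J}x_I^2|I|^t .
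\]
As $\sum_{J\supset I}\ell_J^{-2}\lesssim1$, it follows that
\[
\sum_{J\subset J_0}(\mathcal Ax)_J^2|J|^t\lesssim\sum_{I\subset J_0}x_I^2|I|^t\le|J_0|^t
\]
for every arc $J_0$. This proves \eqref{opb}.

Condition \eqref{opa} is an embedding of the type studied in \cite{Xi}; we include the short argument. Take $x=[D_mf]$, normalized as above. For $I\subset J_0$, \eqref{hardy} and the Cauchy--Schwarz inequality give
\[
[f]_I^2\lesssim\ell_{J_0}^2+\sum_{I\subset J\subset J_0}x_J^2\ell_J^2 .
\]
Therefore
\begin{align*}
\sum_{I\subset J_0}[f]_I^2y_I^2|I|^t&\lesssim|J_0|^t+\sum_{J\subset J_0}x_J^2\ell_J^2\sum_{I\subset J}y_I^2|I|^t\\
&\lesssim|J_0|^t+\sum_{J\subset J_0}x_J^2|J|^t\lesssim|J_0|^t .\qedhere
\end{align*}
\end{proof}

\begin{remark}\label{examples}
Let $0<s<t\le1$ and $b(z)=\sum_j2^{-j(1-s)/2}z^{2^j}$. Then $\delta|b'|\lesssim\delta^{(1-s)/2}$, while $\int_\D|b'|^2\delta^sdA=\infty$. So the corresponding matrix is bounded on $Q_t$ but not on $Q_s$.

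Next let $b(z)=\sum_{j\ge1}j^{-5/4}z^{2^j}$. Then $\delta|b'|\lesssim(\log\frac e\delta)^{-5/4}$, so the matrix is bounded on $\mathcal B$. It is not bounded on $BMOA$, because summing the condition of Theorem~\ref{Qs}(i) over the arcs of length $2^{-k}$ would give $\sum_{j\ge k}j^{-5/2}=O(k^{-2})$. Thus the independence of $s$ in Theorem~\ref{thA} fails for general sequences, even for nonnegative ones.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} P. Ahern and J. Bruna, \emph{Maximal and area integral characterizations of Hardy--Sobolev spaces in the unit ball of $\mathbb C^n$}, Rev. Mat. Iberoamericana \textbf{4} (1988), 123--153.

\bibitem{AP} A. Aleman and K.-M. Perfekt, \emph{Hankel forms and embedding theorems in weighted Dirichlet spaces}, Int. Math. Res. Not. (2012), no. 19, 4435--4448.

\bibitem{ARS} N. Arcozzi, R. Rochberg and E. Sawyer, \emph{Carleson measures for analytic Besov spaces}, Rev. Mat. Iberoamericana \textbf{18} (2002), 443--510.

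\bibitem{ARSW} N. Arcozzi, R. Rochberg, E. Sawyer and B. D. Wick, \emph{Bilinear forms on the Dirichlet space}, Anal. PDE \textbf{3} (2010), 21--47.

\bibitem{ASX} R. Aulaskari, D. A. Stegenga and J. Xiao, \emph{Some subclasses of BMOA and their characterization in terms of Carleson measures}, Rocky Mountain J. Math. \textbf{26} (1996), 485--506.

\bibitem{AY} J. Az\'ema and M. Yor, \emph{Une solution simple au probl\`eme de Skorokhod}, S\'eminaire de Probabilit\'es XIII, Lecture Notes in Math. 721, Springer, 1979, 90--115.

\bibitem{BGSW} G. Bao, K. Guo, F. Sun and Z. Wang, \emph{Hankel matrices acting on the Dirichlet space}, arXiv:2401.09188.

\bibitem{CF} C. Cascante and J. F\`abrega, \emph{Bilinear forms on weighted Besov spaces}, arXiv:1305.7352.

\bibitem{CO} C. Cascante and J. M. Ortega, \emph{On a characterization of bilinear forms on the Dirichlet space}, Proc. Amer. Math. Soc. \textbf{140} (2012), 2429--2440.

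\bibitem{CGP} C. Chatzifountas, D. Girela and J. \'A. Pel\'aez, \emph{A generalized Hilbert matrix acting on Hardy spaces}, J. Math. Anal. Appl. \textbf{413} (2014), 154--168.

\bibitem{CV} W. S. Cohn and I. E. Verbitsky, \emph{Factorization of tent spaces and Hankel operators}, J. Funct. Anal. \textbf{175} (2000), 308--329.

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972), 137--193.

\bibitem{FJ} M. Frazier and B. Jawerth, \emph{A discrete transform and decompositions of distribution spaces}, J. Funct. Anal. \textbf{93} (1990), 34--170.

\bibitem{GP} P. Galanopoulos and J. \'A. Pel\'aez, \emph{A Hankel matrix acting on Hardy and Bergman spaces}, Studia Math. \textbf{200} (2010), 201--220.

\bibitem{GM1} D. Girela and N. Merch\'an, \emph{A generalized Hilbert operator acting on conformally invariant spaces}, Banach J. Math. Anal. \textbf{12} (2018), 374--398.

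\bibitem{GM2} D. Girela and N. Merch\'an, \emph{A Hankel matrix acting on spaces of analytic functions}, Integral Equations Operator Theory \textbf{89} (2017), 581--594.

\bibitem{HN} L. I. Hedberg and Yu. Netrusov, \emph{An axiomatic approach to function spaces, spectral synthesis, and Luzin approximation}, Mem. Amer. Math. Soc. \textbf{188} (2007), no. 882.

\bibitem{JPS} S. Janson, J. Peetre and S. Semmes, \emph{On the action of Hankel and Toeplitz operators on some function spaces}, Duke Math. J. \textbf{51} (1984), 937--958.

\bibitem{Lu} D. H. Luecking, \emph{Embedding theorems for spaces of analytic functions via Khinchine's inequality}, Michigan Math. J. \textbf{40} (1993), 333--358.

\bibitem{MV} V. G. Maz'ya and I. E. Verbitsky, \emph{The Schr\"odinger operator on the energy space: boundedness and compactness criteria}, Acta Math. \textbf{188} (2002), 263--302.

\bibitem{Ne} Z. Nehari, \emph{On bounded bilinear forms}, Ann. of Math. (2) \textbf{65} (1957), 153--162.

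\bibitem{PZ} J. Pau and R. Zhao, \emph{Weak factorization and Hankel forms for weighted Bergman spaces on the unit ball}, Math. Ann. \textbf{363} (2015), 363--383.

\bibitem{St} D. A. Stegenga, \emph{Multipliers of the Dirichlet space}, Illinois J. Math. \textbf{24} (1980), 113--139.

\bibitem{Tent} \emph{Weak factorization and Hankel forms for holomorphic Hardy type tent spaces}, preprint, arXiv:2612.14473.

\bibitem{Wi} H. Widom, \emph{Hankel matrices}, Trans. Amer. Math. Soc. \textbf{121} (1966), 1--35.

\bibitem{Wu} Z. Wu, \emph{Carleson measures and multipliers for Dirichlet spaces}, J. Funct. Anal. \textbf{169} (1999), 148--163.

\bibitem{Xi} J. Xiao, \emph{The $Q_p$ Carleson measure problem}, Adv. Math. \textbf{217} (2008), 2075--2088.

\bibitem{Zhu} K. Zhu, \emph{Operator Theory in Function Spaces}, 2nd ed., Amer. Math. Soc., 2007.

\end{thebibliography}

\end{document}
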